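\documentclass[11pt,oneside,reqno]{article}
\usepackage[width=15.7cm,height=24cm,centering]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[authoryear]{natbib}
\usepackage{enumitem}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue,linkcolor=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\title{Gaussian Fluctuations of Minimum Perfect Matchings\\ in Dimensions Three and Higher}
\author{Claude}
\date{Autonomous unpublished manuscript}
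\maketitle

\noindent{\bf Abstract:}
We prove a central limit theorem for the length of a minimum perfect matching of $n$ independent random points in $[0,1]^d$, for every $d\ge3$. The planar case was recently settled by Su, whose method needs the surface of a block to be no larger in order than the square root of its volume. We show that in every dimension the effect of distant boundary conditions on a block replacement is, on average, at most of the order of the block's diameter. The proof uses the canonical dual solution of the matching problem. Where its moats are deep, they isolate the block from the boundary. Where they are shallow, a dependence on the boundary would force a balance along alternating paths that the motion of a single point destroys. The limit holds in quadratic Wasserstein distance, for Poisson and fixed sample sizes, for every norm, and for every sampling law on the cube. We identify the dependence of the limiting variance on the law and show that it is positive unless the law is purely singular.

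\section{Introduction}\label{sec:introduction}

A minimum perfect matching of $n$ uniform points in $D=[0,1]^d$, $d\ge2$, has length of order $n^{1-1/d}$ \citep{Yukich1998} and variance $O(n^{1-2/d})$ \citep{Feng2026}. A central limit theorem for this length is one of the open problems in \citet[Section~5]{Chatterjee2014}. \citet{Su2026} proved it for $d=2$, jointly with the tour length and the Held--Karp value. We prove it for all $d\ge3$.

The general plan is the planar one. Cut the cube into cells, and show that the difference between the total cost and the sum of the cell costs has negligible variance. Work at unit intensity, and let $Q$ be a cell of side $K$. Resample a block $B\subset Q$ of side $b$, keeping the parity of its count. Let $\Delta_B$ be the difference between the resulting changes in the total cost and in the cost of $Q$. The cell contains about $(K/b)^d$ blocks and its cost has variance of order $K^d$. Summing over blocks is therefore useful only if $\Delta_B$ is small compared with $b^{d/2}$.

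Cutting and repairing along $\partial B$ suggests a bound of surface order $b^{d-1}$. This equals $b^{d/2}$ in the plane, where Su's multiscale argument gains the missing factor. For $d\ge3$ it is too large by a power of $b$. Our main estimate replaces the surface by the diameter:
\begin{equation}\label{eq:intro}
 \limsup_{K\to\infty}\ \frac1{\#\{\text{blocks}\}}\sum_{B}\E\Delta_B^2\le Cb^2,
\end{equation}
uniformly over the configuration outside $Q$. Since $b^2=o(b^d)$, one scale then suffices.

We prove \eqref{eq:intro} by duality. The cost of $Q$ equals the total weight of a system of nested regions, called moats, each containing an odd number of points. The matching induced in $Q$ by any exterior is nearly optimal, so it crosses most moats exactly once. Call the weight of the small moats around a location its depth.

If a block is deep, then some moat around it is crossed only once by each of the two matchings that we need to compare. At most two alternating paths can escape from the block. They can be closed up inside it at the cost of its diameter.

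At shallow locations, we show that the exterior has almost no effect on the gradient of the cost. The matchings with and without the exterior differ along long alternating paths. The moats keep the alternating sum of edge lengths bounded between shallow points of such a path. At a suitable scale, the values of this sum before and after a typical point have almost the same empirical distribution. Moving that one point shifts the second distribution relative to the first, so agreement can hold for only a small set of its positions.

\subsection{Gaussian limits and changes of sampling law}

Fix a norm $\nu$ on $\R^d$. Let $\mu=g\,dx+\tau$ be a Borel probability on $D$, with $\tau\perp dx$, and put
\[
 I_1=\int_Dg^{1-1/d}\,dx,\qquad I_2=\int_Dg^{1-2/d}\,dx .
\]
Let $H_{n,\mu}$ be the minimum $\nu$-length of a perfect matching of $n$ independent points with law $\mu$, the origin being added when $n$ is odd. Let $P_{\lambda,\mu}=H_{N,\mu}$, where $N$ is an independent Poisson variable of mean $\lambda$.

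\begin{theorem}[Matching limits]\label{thm:main}
Let $d\ge3$. There are $\beta>0$ and $\sigma>0$, depending only on $d$ and $\nu$, such that the following holds with $\kappa=(1-1/d)\beta$. For every Borel probability $\mu$ on $D$,
\begin{equation}\label{eq:main-fixed}
 \frac{H_{n,\mu}-\E H_{n,\mu}}{n^{1/2-1/d}}
 \xrightarrow[n\to\infty]{W_2}
 \mathcal N\bigl(0,\ \sigma^2I_2+\kappa^2(I_2-I_1^2)\bigr),
\end{equation}
and
\begin{equation}\label{eq:main-poisson}
 \left(\frac{P_{\lambda,\mu}-\E P_{\lambda,\mu}}{\lambda^{1/2-1/d}},\ \frac{N-\lambda}{\sqrt\lambda}\right)
 \xrightarrow[\lambda\to\infty]{W_2}
 \mathcal N_2\!\left(0,\begin{pmatrix}(\sigma^2+\kappa^2)I_2&\kappa I_1\\ \kappa I_1&1\end{pmatrix}\right).
\end{equation}
The constant $\beta$ is the first-order coefficient: $\lambda^{-(1-1/d)}\E P_{\lambda,\mu}\to\beta I_1$.
\end{theorem}

By Cauchy--Schwarz, $I_1^2\le I_2$. The limit in \eqref{eq:main-fixed} is thus nondegenerate exactly when $\mu$ is not purely singular. The planar theorem of \citet{Su2026} assumes $g>0$ almost everywhere; no assumption on $\mu$ is needed here. Together, the two theorems settle the classical case in all dimensions $d\ge2$.

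\begin{corollary}[Uniform Euclidean samples]\label{cor:uniform}
Let $d\ge2$. For even $n$, let $H_n$ be the length of a minimum Euclidean perfect matching of $n$ independent uniform points in $D$. There is $\sigma_d\in(0,\infty)$ such that
\[
 \Var H_n\sim\sigma_d^2\,n^{1-2/d},\qquad
 \frac{H_n-\E H_n}{\sqrt{\Var H_n}}\Longrightarrow\mathcal N(0,1).
\]
\end{corollary}

We do not obtain the corresponding statement for tours or for the Held--Karp value when $d\ge3$; see Section~\ref{sec:scope}.

\subsection{Dual comparisons and related work}

For $d\ge3$, earlier results on the fluctuations concern their order. \citet[Section~11.5]{Talagrand1995} bounded the variance by $n^{1-2/d}$ up to logarithms, which \citet{Feng2026} removed. \citet{Chatterjee2019} proved lower bounds of the same order for a class of laws that does not include the uniform one. Central limit theorems are known for matching problems with independent weights: on sparse random graphs \citep{Cao2021}, for random assignment \citep{Mordant2026}, and for the monomer--dimer ground state on $\mathbb Z^d$ \citep{KrishnanRay2024}.

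The last of these is the closest to our treatment of shallow points. Following \citet{NewmanStein2001}, Krishnan and Ray superimpose two ground states and exclude infinite disagreement paths by a local perturbation. Their perturbation relies on the possibility of leaving a vertex unmatched, which a perfect matching does not offer. The use of dual slack to constrain nearly optimal matchings appears in \citet{Aldous2001}.

The dual solution itself is classical. It is the geometric form of the potential of \citet{Sebo1990} and of the canonical duals in \citet{CyganGabowSankowski2015}. The moat picture comes from \citet{JungerPulleyblank1995}; see also \citet{PetracheZust2016}. We derive what we need from Edmonds' theorem.

Several probabilistic devices are taken from \citet{Su2026}: replacement at fixed parity, moment bounds along a space-filling curve, approximation by independent cells, and the passage to a fixed count. Parities are also separated in \citet{Feng2026}, and the parity coupling below is a case of that in \citet{Pinelis2020}. We reprove these tools in the form required. The new ingredient is Theorem~\ref{thm:boundary}.

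\subsection{Organization and notation}

Section~\ref{sec:boundary} states the boundary comparison. Section~\ref{sec:probability} gives two moment inequalities. Section~\ref{sec:moats} constructs the moats, and Section~\ref{sec:proof} proves the comparison. Section~\ref{sec:laws} deduces the Gaussian limits, and Section~\ref{sec:positive} proves $\sigma>0$. Section~\ref{sec:scope} records what remains open.

A configuration is a finite family of labeled points, possibly coincident, and $+$ denotes disjoint union. For an even configuration $U$, let $H(U)$ be its minimum matching length. Distances and diameters refer to $\nu$, and $\nu(G)$ is the total edge length of a graph $G$. For even $U,U'$,
\begin{equation}\label{eq:triangle}
 |H(U)-H(U')|\le H(U\triangle U').
\end{equation}
Indeed, the union of matchings of $U$ and $U\triangle U'$ contains paths pairing the labels of $U'$, and these can be shortcut. In particular, $H$ is $1$-Lipschitz in each point, and adding two coincident labels does not change it.

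For a configuration $\xi$ in a specified cube, $\bar\xi$ denotes $\xi$ if $|\xi|$ is even, and $\xi$ with one more label at the lowest corner otherwise.

There is a surjection $\phi:[0,1]\to D$ with $\nu(\phi(s)-\phi(t))\le C|s-t|^{1/d}$ \citep{Milne1980}. By H\"older's inequality, ordering $m$ points of a cube of side $K$ along the rescaled curve gives
\begin{equation}\label{eq:order}
 \sum_{i<m}\nu(x_{i+1}-x_i)^q\le CK^qm^{1-q/d},\qquad q=1,2.
\end{equation}
Hence $H(U)\le CK|U|^{1-1/d}$ in such a cube.

Throughout the proofs $d\ge3$, and $c,C$ depend only on $d$ and $\nu$ unless indicated. Convergence in $W_2$ is equivalent to weak convergence together with convergence of second moments.

\section{The boundary comparison}\label{sec:boundary}

Let $Q=[0,K]^d$, and let $\mathcal P$ be a Poisson process of unit intensity on $Q$. An \emph{exterior} is a deterministic even configuration $O$ with no label in the interior of $Q$. For even $U$ in $Q$, put
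\[
 F_O(U)=H(U+O)-H(U),
\]
and write $F_O$ for $F_O(\bar{\mathcal P})$.

For $1\le b\le K$, let $\mathcal B$ be the partition of $Q$ into $\lfloor K/b\rfloor^d$ equal cubes, called blocks. Their side lies in $[b,2b]$. For $B\in\mathcal B$, obtain $\mathcal P^{(B)}$ by resampling the points in $B$ conditionally on the parity of their number. Set
\[
 \Delta_B=F_O(\bar{\mathcal P})-F_O\bigl(\overline{\mathcal P^{(B)}}\bigr).
\]

\begin{theorem}[Comparison at the diameter scale]\label{thm:boundary}
The following statements hold.
\begin{enumerate}[label=(\roman*),leftmargin=*]
\item For every $b\ge1$,
\[
 \limsup_{K\to\infty}\ \sup_O\ \frac1{|\mathcal B|}\sum_{B\in\mathcal B}\E\Delta_B^2\le Cb^2.
\]
\item As $s\to\infty$,
\[
 \varepsilon(s):=\sup_{K^d\ge s}\ \sup_O\ K^{-d}\Var F_O\longrightarrow0 .
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Part (i) is proved in Section~\ref{sec:proof}. For (ii), order the blocks so that consecutive ones share a face. By \eqref{eq:triangle}, Lemma~\ref{lem:martingale} below applies to $F_O$ with $w_i=Cb$ for all blocks but the last, and $w_i=CK$ for the last. Thus
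\[
 \Var F_O\le C\sum_B\E\Delta_B^2+C|\mathcal B|b^2+CK^2 .
\]
By (i), $\limsup_K\sup_OK^{-d}\Var F_O\le Cb^{2-d}$. Let $b\to\infty$.
\end{proof}

\section{Moment inequalities under a parity constraint}\label{sec:probability}

Adding one point also adds or removes a distant completion label. The first lemma corrects this change of parity in a nearby part of the sample.

\begin{lemma}[Parity martingale]\label{lem:martingale}
Let $\xi_1,\dots,\xi_m$ be independent Poisson configurations with finite intensities carried by sets $B_1,\dots,B_m$, and suppose $\E|\xi_i|\ge1$ for $i\ge2$. A change at $i$ is the insertion or deletion in $\xi_i$ of one point of $B_i$. Let $F=F(\xi_1,\dots,\xi_m)\in L^p$, $p\ge2$, and let $w_1,\dots,w_m\ge0$. Suppose that changes at $i$ and at $j>i$ together alter $F$ by at most $w_i+\dots+w_{j-1}$, and that a change at $i$ alone alters it by at most $w_i+\dots+w_m$. Then
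\[
 \|F-\E F\|_p^2\le C_p\sum_{i=1}^m\bigl(\|F-F^{(i)}\|_p^2+w_i^2\bigr),
\]
where $F^{(i)}$ is obtained by resampling $\xi_i$ conditionally on its parity $\pi_i$.
\end{lemma}

\begin{proof}
Let $N_0$ and $N_1$ have the laws of a Poisson variable of positive mean, conditioned to be even and odd. On odd $j$, the ratio $\Pp(N_1=j)/\Pp(N_0+1=j)$ is proportional to $1/j$. So is $\Pp(N_0=j)/\Pp(N_1+1=j)$ on even $j$, with the value $\infty$ at $0$. Hence $N_1\le N_0+1$ and $N_0\le N_1+1$ stochastically, and the quantile coupling has $|N_0-N_1|=1$. With common locations, the even and odd versions of a Poisson configuration then differ by exactly one point.

Let $\mathcal F_i=\sigma(\xi_1,\dots,\xi_i)$. The $i$th martingale increment of $F$ is
\[
 \E[F-F^{(i)}\mid\mathcal F_i]+\bigl(\E[F\mid\mathcal F_{i-1},\pi_i]-\E[F\mid\mathcal F_{i-1}]\bigr).
\]
The second term vanishes if $\xi_i$ has zero intensity. Otherwise, fix $\xi_1,\dots,\xi_{i-1}$ and couple two continuations with opposite values of $\pi_i$, differing by one point in $\xi_i$.

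For $j>i$, the law of $\pi_j$ is a mixture: it is even with probability $e^{-2\E|\xi_j|}\le e^{-2}$, and is a fair bit otherwise. Let $\theta>i$ be the first index at which the fair alternative is chosen, with $\theta=m+1$ if there is none. At $\theta$, give the two continuations opposite fair parities and configurations differing by one point. At all other indices $j>i$, use identical configurations. Both continuations have the correct law, and the two values of $F$ differ by at most $w_i+\dots+w_{\theta-1}$. The second term is therefore at most $\sum_{j\ge i}e^{-2(j-i)}w_j$ in absolute value.

The squares of these bounds sum to at most $C\sum_jw_j^2$. The inequalities of Burkholder and Minkowski finish the proof.
\end{proof}

\begin{lemma}[Moments for arbitrary intensities]\label{lem:moments}
Let $\xi$ be a Poisson configuration in a cube of side $h$, with any intensity measure of total mass $u$. For every even configuration $O$ in $\R^d$ and every $p\ge2$,
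\[
 \|H(\bar\xi+O)-\E H(\bar\xi+O)\|_p\le C_p\,h\,(1+u)^{1/2-1/d}.
\]
\end{lemma}

\begin{proof}
Scale the cube to $D$, and put $F=H(\bar\xi+O)$. For $u<1$, use $|F-H(O)|\le C(|\xi|+1)$.

For $u\ge1$, let $X$ be distributed according to the normalized intensity, and let $q$ be the quantile function of $\min\phi^{-1}(X)$. We may realize $\xi$ as the image under $\phi\circ q$ of a Poisson process of intensity $u$ on $(0,1)$. Divide this interval into $m=\lfloor u\rfloor$ equal parts, with images $\xi_1,\dots,\xi_m$. Each has mean count in $[1,2]$.

Put $t_0=0$, $t_m=1$, and $t_i=q(i/m)$ otherwise. Then $\xi_i$ lies in $\phi([t_{i-1},t_i])$, whose diameter is at most $\delta_i=C(t_i-t_{i-1})^{1/d}$, and consecutive such sets meet. By \eqref{eq:triangle}, $\|F-F^{(i)}\|_p\le C_p\delta_i$, and Lemma~\ref{lem:martingale} applies with $w_i=\delta_i+\delta_{i+1}$ for $i<m$ and $w_m=C$. Finally, $\sum_i\delta_i^2\le Cm^{1-2/d}$.
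\end{proof}

\section{Moats and nearly optimal matchings}\label{sec:moats}

\subsection{The canonical dual solution}

Let $U$ be an even configuration in $Q=[0,K]^d$, $K\ge1$. Add a root label $r$ at the origin, put $W=U+r$, and define
\[
 \Phi(x)=\Phi_U(x)=H(W+x),\qquad x\in\R^d .
\]
This function is $1$-Lipschitz. For $v\in W$ we have $\Phi(v)=H(W-v)$, and consideration of the partner of $x$ gives $\Phi(x)=\min_{v\in W}\{\nu(x-v)+\Phi(v)\}$. Thus $\{\Phi\le t\}$ is the union of the closed balls of radius $t-\Phi(v)$ about the labels $v$ with $\Phi(v)\le t$.

A \emph{moat} at level $t$ is a connected component of $\{\Phi\le t\}$ that does not contain $r$. Any two moats are nested or disjoint. The \emph{weight} of a family of moats is the integral over $t$ of the number of its members at level $t$. An edge \emph{crosses} a moat if exactly one of its endpoints lies in it.

\begin{lemma}[Moat duality]\label{lem:moats}
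Every moat contains an odd number of labels of $U$, and the moats have total weight $H(U)$. For all $x,y\in\R^d$, the moats crossed by the edge $xy$ have weight at most $\nu(x-y)$.
\end{lemma}

\begin{proof}
Let $w$ maximize $\Phi$ on the segment $[x,y]$. A moat containing $x$ but not $y$ has level in $[\Phi(x),\Phi(w))$, an interval of length at most $\nu(x-w)$. Adding the symmetric bound proves the last assertion.

For the others, assume $U\ne\varnothing$. We use the laminar form of the theorem of \citet{Edmonds1965}; see \citet[Chapters~25--26]{Schrijver2003}. For real edge costs on a complete graph of even order, it gives a laminar family of odd vertex sets $A$ and real numbers $y_A$ with three properties. First, $y_A\ge0$ if $|A|\ge3$. Second, each edge costs at least the sum of $y_A$ over the sets it leaves. Third, $\sum_Ay_A$ is the minimum cost of a perfect matching.

Apply this to $W$ with an extra vertex $*$, where the edge $*v$ costs $-\Phi(v)$. The minimum is zero. For every $w\in W$, it is attained by $*w$ together with an optimal matching $M_w$ of $W-w$. Replace each set containing $*$ by its complement, adding the weights of equal sets. This gives a laminar family $\mathcal L$ of odd subsets of $W$. We include $W$ and all singletons in $\mathcal L$, and discard any other set with $y_A=0$. Put
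\[
 t_A=-\sum_{A'\in\mathcal L,\ A'\supseteq A}y_{A'},
\]
and let $A(u,v)$ be the smallest member containing two given labels. By complementary slackness, each edge $*v$ is tight, so $t_{\{v\}}=\Phi(v)$. The other constraints become
\begin{equation}\label{eq:dual}
 2t_{A(u,v)}\le\nu(u-v)+\Phi(u)+\Phi(v),
\end{equation}
with equality on the edges of every $M_w$. Complementary slackness also shows that no edge of $M_w$ leaves a member of $\mathcal L$ containing $w$.

If $A^+$ is the parent of $A\ne W$, then $t_{A^+}-t_A=y_A$. This is nonnegative for $A=\{v\}$ as well. Indeed, take $w\in A^+-v$. The partner $u$ of $v$ in $M_w$ lies in $A^+$, and equality in \eqref{eq:dual} gives $t_{A^+}\ge\Phi(v)$.

Fix $t$, and call the maximal members with $t_A\le t$ classes. They partition the labels with $\Phi(v)\le t$. The balls about two such labels meet exactly when the right side of \eqref{eq:dual} is at most $2t$, and then the labels are in the same class. Conversely, let $u\ne w$ be in one class $A$. Then $M_u\triangle M_w$ contains a path from $u$ to $w$ inside $A$. By equality in \eqref{eq:dual}, consecutive balls on this path meet.

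The classes are therefore the label sets of the components of $\{\Phi\le t\}$, and they are odd. A member $A\ne W$ is a class exactly for $t\in[t_A,t_{A^+})$. The total weight of the moats is thus
\[
 \sum_{A\not\ni r}y_A=-\sum_{A\ni r}y_A=\Phi(r)=H(U).\qedhere
\]
\end{proof}

Let $G$ be a finite multigraph on labeled points whose labels of odd degree are exactly those of $U$. It crosses every moat an odd number of times. Lemma~\ref{lem:moats} gives
\begin{equation}\label{eq:excess}
 \text{weight of the moats crossed more than once by }G\ \le\ \tfrac12\bigl(\nu(G)-H(U)\bigr).
\end{equation}

\subsection{Small moats and depth}

Put $\rho=K^{1/8}$. A moat $\Omega$ is \emph{small} if $\vol(\Omega\cap Q)\le\rho$, and \emph{large} otherwise. The \emph{depth} $Y_U(x)$ is the weight of the small moats containing $x$.

\begin{lemma}\label{lem:depth}
The large moats have weight at most $CK^{d-1/16}$. For even $U,U'$ in $Q$ and $x,y\in\R^d$,
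\begin{equation}\label{eq:depth}
 |Y_U(x)-Y_{U'}(y)|\le2H(U\triangle U')+2\nu(x-y).
\end{equation}
\end{lemma}

\begin{proof}
Among the label sets of large moats, take the inclusion-minimal ones. Large moats realizing them are disjoint, so there are at most $K^d/\rho$ of them. Choose one label from each. By \eqref{eq:order}, these labels and $r$ lie on a path of length at most $CK(K^d/\rho)^{1-1/d}\le CK^{d-1/16}$. The path crosses every large moat, so Lemma~\ref{lem:moats} gives the first claim.

The number $\Phi_U(x)+Y_U(x)$ is the infimum of the levels $t\ge\Phi_U(x)$ at which the component of $x$ contains $r$ or has volume greater than $\rho$ in $Q$. Put $a=H(U\triangle U')+\nu(x-y)$. By \eqref{eq:triangle}, the union of that component with $[x,y]$ lies in $\{\Phi_{U'}\le t+a\}$, and it is connected. Hence
\[
 \Phi_{U'}(y)+Y_{U'}(y)\le\Phi_U(x)+Y_U(x)+a.
\]
Since $|\Phi_{U'}(y)-\Phi_U(x)|\le a$, symmetry gives \eqref{eq:depth}.
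\end{proof}

\subsection{The matching induced by an exterior}

Let $M$ be an optimal matching of $U$, and let $M'$ be one of $U+O$. Let $U_\partial$ be the even set of labels of $U$ that $M'$ pairs with $O$. Form a matching $M''$ of $U$ from the edges of $M'$ within $U$ and an optimal matching of $U_\partial$. By \eqref{eq:triangle},
\begin{equation}\label{eq:near}
 \nu(M'')=H(U-U_\partial)+H(U_\partial)\le H(U)+2H(U_\partial).
\end{equation}
Thus the moats crossed more than once by $M''$ have weight at most $H(U_\partial)$.

\begin{lemma}\label{lem:exterior}
Let $U=\bar{\mathcal P}$. For every exterior and every measurable choice of $M'$,
\[
 \E|U_\partial|\le CK^{d-1/2},\qquad \E H(U_\partial)\le CK^{d-1/4}.
\]
\end{lemma}

\begin{proof}
For $u\in U_\partial$, let $w_u$ be its partner and choose $p_u\in[u,w_u]\cap\partial Q$. Optimality of $M'$ gives
\[
 \sum_u\nu(u-w_u)\le H(U_\partial)+H(\{p_u\})+\sum_u\nu(p_u-w_u).
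\]
Hence $\sum_u\nu(u-p_u)\le CK|U|^{1-1/d}$, which has expectation at most $CK^d$. The expected number of labels of $U_\partial$ farther than $\sqrt K$ from $\partial Q$ is therefore at most $CK^{d-1/2}$. The same bound holds for the expected number of labels of $U$ within that distance. The second estimate follows from $H(U_\partial)\le CK|U_\partial|^{1-1/d}$ and Jensen's inequality.
\end{proof}

\section{Proof of the boundary comparison}\label{sec:proof}

\subsection{Shallow points and alternating sums}

We begin with a bound on the translates that bring a function close to a given target. Norms of functions on $\R$ are $L^2$ norms.

\begin{lemma}\label{lem:shift}
Let $a,a'\in L^2(\R)$, with $a\ge0$, $\int a\le1$, and $\|a\|\ge c_0>0$. For $0<\eta\le c_0/2$, the set $\Sigma=\{s:\|a(\cdot-s)-a'\|\le\eta\}$ has Lebesgue measure at most $8\eta/c_0^3$.
\end{lemma}

\begin{proof}
Suppose $s_0\in\Sigma$, and put $j=\lfloor c_0/(2\eta)\rfloor\ge c_0/(4\eta)$. If $t=j(s-s_0)$ with $s\in\Sigma$, then $\|a(\cdot-t)-a\|\le2j\eta\le\|a\|$. Hence $\langle a(\cdot-t),a\rangle\ge c_0^2/2$. This inner product is nonnegative for all $t$, and its integral over $t$ is at most one. Therefore $j|\Sigma|\le2/c_0^2$.
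\end{proof}

Write $\mathcal P=(x_1,\dots,x_N)$, where the points are independent and uniform given $N$, and let $U=\bar{\mathcal P}$. The gradient $\nabla_iF_O$ in the variable $x_i$ exists almost surely and is bounded by $C$.

\begin{proposition}[Shallow points]\label{prop:shallow}
For every fixed $T>0$,
\[
 \lim_{K\to\infty}\ \sup_O\ K^{-d}\,\E\sum_{i=1}^N|\nabla_iF_O|\,\1\{Y_U(x_i)\le T\}=0 .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: disagreement paths.}
Label the completion point by $0$ and the exterior by negative integers. Fix an enumeration $\iota$ of the unordered pairs of integers. Among the optimal matchings of any even set of labels, select the one minimizing $\sum_e2^{\iota(e)}$. Every subset of a selected matching is then the selected matching of the labels it covers. Choose $M$ and $M'$ by this rule.

It follows that $M\triangle M'$ has no cycle. The labels of $U$ with different partners in $M$ and $M'$ thus form $|U_\partial|/2$ disjoint alternating paths in $U$, with endpoints in $U_\partial$. Their edges belong alternately to $M$ and $M''$. Off these paths, $\nabla_iF_O=0$ almost surely. Here and below we use that two Lipschitz functions have the same gradient almost everywhere on a set where their difference is constant.

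List each path as $u_1,\dots,u_m$, starting from the endpoint with the smaller label. Define
\[
 S_1=0,\qquad S_{j+1}=S_j+(-1)^{j}\nu(u_{j+1}-u_j).
\]

\emph{Step 2: the moats bound the alternating sum.}
Call a moat regular if it is small and is crossed exactly once by each of $M$ and $M''$. Let $\chi(e)\ge0$ be the length of an edge $e$ minus the weight of the regular moats it crosses. If $\Lambda$ is the weight of the large moats, the regular moats have weight at least $H(U)-\Lambda-H(U_\partial)$. With \eqref{eq:near}, this gives
\[
 \sum_{e\in M}\chi(e)+\sum_{e\in M''}\chi(e)\le2\Lambda+4H(U_\partial).
\]
By Lemmas~\ref{lem:depth} and~\ref{lem:exterior}, the expectation is at most $CK^{d-1/16}$.

Consider a subpath from $u_j$ to $u_k$, $j<k$. It crosses a regular moat at most once with each sign. If the moat contains neither endpoint, the number of crossings is even, so they cancel. Hence
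\begin{equation}\label{eq:alternating}
 |S_k-S_j|\le Y_U(u_j)+Y_U(u_k)+\sum_{l=j}^{k-1}\chi(u_lu_{l+1}).
\end{equation}

\emph{Step 3: choice of a scale.}
On each path, let $\Psi_j=\1_{[S_j,S_j+1]}\in L^2(\R)$ for $1\le j\le m$, and let $\Psi_j=0$ for other integers $j$. Define
\[
 a_\ell^\pm(u_j)=\frac1\ell\sum_{k=1}^\ell\Psi_{j\pm k}.
\]
The map from the sequence $\Psi$ to $a_\ell^+-a_\ell^-$ is a convolution. For $|\theta|\le\pi$, its Fourier multiplier has modulus
\[
 \frac2\ell\left|\sum_{k=1}^\ell\sin k\theta\right|\le C\min\{\ell|\theta|,(\ell|\theta|)^{-1}\}.
\]
The squares have a bounded sum over dyadic $\ell$. Plancherel's identity, summed over the paths, gives
\[
 \sum_{p\ge0}\sum_v\|a_{2^p}^+(v)-a_{2^p}^-(v)\|^2\le C|U|.
\]
For each integer $J\ge1$ there is therefore a deterministic $\ell\in\{2^{J+1},2^{J+2},\dots,2^{2J}\}$, depending on $K$ and $O$, such that
\begin{equation}\label{eq:scale}
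 \E\sum_v\|a_\ell^+(v)-a_\ell^-(v)\|^2\le CK^d/J .
\end{equation}

\emph{Step 4: discarded labels.}
Fix $L\ge1$ and $\alpha\in(0,1)$. Put $c_0=\alpha/\sqrt{4T+3}$, fix $0<\eta\le c_0/2$, and take $J$ with $2^J\alpha\ge1$. Let $\mathcal S$ be the set of path labels of depth at most $T$. Discard $v\in\mathcal S$ in each of the following cases.
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item It is an endpoint, the completion label, or a partner of that label. There are at most $|U_\partial|+3$ such labels.
\item One of its two path edges is longer than $L$. By \eqref{eq:near}, the expected number is at most $CK^d/L$.
\item The sum of $\chi$ over the next $\ell$ edges of its path exceeds one. The expected number is at most $C\ell K^{d-1/16}$.
\item Fewer than $\alpha\ell$ of the next $\ell$ labels on its path are in $\mathcal S$. Cut the paths into at most $|U|/\ell+|U_\partial|$ runs of at most $\ell$ labels. In each run, only the last $\lceil\alpha\ell\rceil$ members of $\mathcal S$ can be of this kind. Their number is at most $2\alpha|U|+2\ell|U_\partial|$.
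\item $\|a_\ell^+(v)-a_\ell^-(v)\|>\eta$. By \eqref{eq:scale}, the expected number is at most $CK^d/(J\eta^2)$.
\end{enumerate}
Suppose that $v=u_j\in\mathcal S$ is retained. By \eqref{eq:alternating}, at least $\alpha\ell$ of the functions $\Psi_{j+1},\dots,\Psi_{j+\ell}$ are supported in $[S_j-2T-1,S_j+2T+2]$. Cauchy--Schwarz on this interval gives the first inequality in
\begin{equation}\label{eq:retained}
 \|a_\ell^+(v)\|\ge c_0,\qquad \|a_\ell^+(v)-a_\ell^-(v)\|\le\eta .
\end{equation}

\emph{Step 5: moving one point.}
Fix $N$, three distinct labels $i,j,j'\in\{1,\dots,N\}$, and all positions except $x_i$. Consider the positions $x_i$ for which the partners of $i$ in $M$ and $M'$ are $j$ and $j'$. By the selection rule, the two matchings are constant on this set. So are the oriented paths, and $F_O$ differs by a constant from
\[
 f(x_i)=\nu(x_i-x_{j'})-\nu(x_i-x_j).
\]
On the path through $i$, the values of $S$ before $i$ do not depend on $x_i$. Those after $i$ equal $\pm f(x_i)$ plus constants, with one common sign. Thus $a_\ell^-(i)$ is a fixed function, while $a_\ell^+(i)$ is the translate by $\pm f(x_i)$ of a fixed function. By Lemma~\ref{lem:shift}, \eqref{eq:retained} confines $f(x_i)$ to a fixed set of measure at most $\zeta=8\eta/c_0^3$.

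Put $f_y(x)=\nu(x-y)-\nu(x)$ and
\[
 \omega(y,\zeta)=\sup_{|\Sigma|\le\zeta}\int_{\nu(x)\le L}\1\{f_y(x)\in\Sigma\}\,|\nabla f_y(x)|\,dx .
\]
By the coarea formula, the integral is a finite absolutely continuous measure in $\Sigma$. Hence $\omega(y,\zeta)\to0$ as $\zeta\to0$, for every $y$. The supremum may be restricted to finite unions of rational intervals, so $\omega$ is measurable. Also $\omega\le CL^d$.

Integrate first over $x_i$ and then over $x_{j'}$, which lies within $2L$ of $x_j$. The retained labels contribute at most
\[
 \E[N(N-1)(N-2)]\,K^{-2d}\int_{\nu(y)\le2L}\omega(y,\zeta)\,dy
 =K^d\int_{\nu(y)\le2L}\omega(y,\zeta)\,dy .
\]
Together with Step 4 and Lemma~\ref{lem:exterior}, this bounds the upper limit in the proposition by
\[
 C\left(\frac1L+\alpha+\frac1{J\eta^2}\right)+\int_{\nu(y)\le2L}\omega(y,8\eta/c_0^3)\,dy .
\]
Let $J\to\infty$, then $\eta\to0$ using dominated convergence, and finally $\alpha\to0$ and $L\to\infty$.
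\end{proof}

\subsection{Deep blocks}

Fix $b\ge1$, and let $\delta=2b\diam D$, which bounds the diameter of every block. Call $B\in\mathcal B$ \emph{admissible} for $U$ if, for some choice of $M'$ and $M''$, both of the following hold:
\begin{enumerate}[label=(\alph*),leftmargin=*]
\item no small moat containing $B$ contains a label of $U_\partial$;
\item the small moats that contain $B$ and are crossed more than once by $M''$ have weight at most one.
\end{enumerate}
A small moat contains at most $\rho$ blocks, and the small moats around one label are nested. For any fixed choice of the matchings, at most $\rho|U_\partial|$ blocks therefore violate (a), and at most $\rho H(U_\partial)$ violate (b). By Lemma~\ref{lem:exterior},
\begin{equation}\label{eq:admissible}
 \sum_{B\in\mathcal B}\Pp(B\text{ is not admissible for }\bar{\mathcal P})\le CK^{d-1/8}.
\end{equation}

\begin{lemma}[Deep blocks]\label{lem:deep}
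Let $U,\widetilde U$ be even configurations in $Q$ with $U\triangle\widetilde U\subset B$, and put $\gamma=H(U\triangle\widetilde U)$. Suppose that $B$ is admissible for $U$ and that $Y_U(x)>\delta+\gamma+1$ for some $x\in B$. Then
\[
 F_O(\widetilde U)-F_O(U)\le2\delta .
\]
\end{lemma}

\begin{proof}
At levels $t\ge\Phi_U(x)+\delta$, the component of $x$ contains $B$. The small moats containing $B$ thus have weight greater than $\gamma+1$.

Let $\widetilde M$ be an optimal matching of $\widetilde U$, and add to it an optimal matching of $U\triangle\widetilde U$. The resulting multigraph has $U$ as its set of odd labels and has length at most $H(U)+2\gamma$. By \eqref{eq:excess}, the moats that it crosses more than once have weight at most $\gamma$. The added edges cross no moat containing $B$.

By admissibility, some moat $\Omega\supset B$ therefore avoids $U_\partial$ and is crossed exactly once by each of $\widetilde M$ and $M''$. Let $Z$ be the set of labels of $U\cup\widetilde U$ in $\Omega$. At these labels $M'$ and $M''$ have the same edges. Hence exactly one edge of $M'$ and one edge of $\widetilde M$ leave $Z$.

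The graph $M'\triangle\widetilde M$ consists of cycles and of paths whose endpoints are the labels of $U\triangle\widetilde U$ and of $O$. A path from $U\triangle\widetilde U$ to $O$ must leave $Z$, so there are at most two such paths. Let $S\subset U\triangle\widetilde U$ be the set of their starting labels. By parity $|S|\in\{0,2\}$, and so $H(S)\le\delta$.

Exchange the edges of $M'$ and $\widetilde M$ along every path with both ends in $U\triangle\widetilde U$. This gives perfect matchings of $(\widetilde U+O)\triangle S$ and $U\triangle S$, with the same total length as before. By \eqref{eq:triangle},
\[
 H(\widetilde U+O)+H(U)\le H(U+O)+H(\widetilde U)+2\delta .\qedhere
\]
\end{proof}

\subsection{Combining the two cases}

\begin{proof}[Proof of Theorem~\ref{thm:boundary}(i)]
Fix an integer $k\ge2$. For a block $B$ with center $x_B$, let $\mathcal G_B$ be generated by the points outside $B$ and the parity of the count in $B$. A \emph{filling} is a completed configuration that agrees with these data and has at most $k$ sample points in $B$. Any two fillings satisfy $H(U\triangle\widetilde U)\le k\delta$. Let $U_0$ be the filling with no sample point in $B$, or with one at $x_B$, according to the parity. Call $B$ deep if $Y_{U_0}(x_B)>(3k+1)\delta+1$. This event belongs to $\mathcal G_B$.

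If $B$ is deep, then \eqref{eq:depth} gives $Y_U(x_B)>(k+1)\delta+1$ for every filling $U$. Apply Lemma~\ref{lem:deep} in both directions. The values of $F_O$ at two fillings for which $B$ is admissible differ by at most $2\delta$.

If $B$ is not deep, then \eqref{eq:depth} gives $Y_U\le T:=(5k+3)\delta+1$ on $B$, for every filling. Put
\[
 \Theta_B=\E\Bigl[\sum_{i:\,x_i\in B}|\nabla_iF_O|\,\1\{Y_{\bar{\mathcal P}}(x_i)\le T\}\Bigm|\mathcal G_B\Bigr].
\]
Let $j\in\{k-1,k\}$ have the prescribed parity, and let $f:B^j\to\R$ give the value of $F_O$ at fillings with $j$ points. Since coincident pairs do not affect $H$, the value at every filling lies in the range of $f$. The conditional probability of having $j$ points in $B$ is bounded below in terms of $b$ and $k$. Hence
\[
 \int_{B^j}|\nabla f|\le C_{b,k}\Theta_B .
\]
After $B$ is rescaled to $D$, these functions are uniformly Lipschitz. For such functions, the oscillation tends to zero with the $L^1$ norm of the gradient, by the Arzel\`a--Ascoli theorem. There is thus $\epsilon=\epsilon(b,k)>0$ such that $\Theta_B\le\epsilon$ forces the oscillation of $f$ to be at most one.

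Let $N_B$ and $N_B'$ be the counts in $B$ before and after resampling. We have shown that $|\Delta_B|\le2\delta+1$ unless one of the following occurs:
\begin{enumerate}[label=(\arabic*),leftmargin=*]
\item $\max\{N_B,N_B'\}>k$;
\item $B$ is not admissible for the original or for the resampled configuration;
\item $\Theta_B>\epsilon$.
\end{enumerate}
Each $\mathcal P^{(B)}$ has the law of $\mathcal P$. By \eqref{eq:admissible} and Proposition~\ref{prop:shallow}, the probabilities of (2) and (3), averaged over $B$, tend to zero uniformly in $O$. In all cases \eqref{eq:triangle} gives $|\Delta_B|\le\delta(N_B+N_B')$. The upper limit in (i) is therefore at most
\[
 (2\delta+1)^2+\delta^2\sup\E\bigl[(N_B+N_B')^2\,\1\{\max(N_B,N_B')>k\}\bigr],
\]
where the supremum is over block sides in $[b,2b]$. Let $k\to\infty$.
\end{proof}

\section{Fixed sampling laws and the variance correction}\label{sec:laws}

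\subsection{Centered cutting}

Fix $\mu=g\,dx+\tau$. Choose $A>1$ such that $\{g=A\}$ and $\{g=1/A\}$ are null sets, and fix $s\ge A$. As $\lambda\to\infty$, put $k=\lfloor(\lambda/s)^{1/d}\rfloor$ and $h=1/k$. Then $\lambda h^d\ge s$ and $\lambda h^d\to s$. Partition $D$ into $k^d$ cubic cells $Q$ of side $h$, assigning their faces by a Borel rule. Let $\xi_Q$ be the part of the Poisson sample in $Q$, and let $u_Q=\lambda\mu(Q)$.

On each cell define
\[
 g_k=h^{-d}\mu(Q),\qquad e_k=h^{-d}\,|\mu-g_k\,dx|(Q),
\]
where $|\cdot|$ denotes total variation. By Lebesgue's differentiation theorem for measures, $g_k\to g$ and $e_k\to0$ almost everywhere. Choose $\eta_k\to0$ with $\vol\{e_k>\eta_k\}\to0$. Call a cell \emph{light} if $g_k<1/A$, \emph{good} if $1/A\le g_k\le A$ and $e_k\le\eta_k$, and \emph{bad} otherwise. The light cells have total mass at most $1/A$. The bad cells have total volume at most $1/A+o(1)$. Define
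\[
 R=P_{\lambda,\mu}-\sum_{Q\text{ good}}H(\bar\xi_Q),
\]
with each cell completed at its own corner.

In a good cell, $\xi_Q$ can be coupled to a homogeneous Poisson configuration with the same count, so that they differ with probability at most $\lambda h^d\eta_k=o(1)$. The means $u_Q$ are bounded, and $|H(\bar\xi_Q+O)-H(O)|\le Ch(|\xi_Q|+1)$. Consequently,
\begin{equation}\label{eq:coupling}
 \text{the coupling changes }H(\bar\xi_Q+O)\text{ by }o(h)\text{ in }L^2,
\end{equation}
uniformly over good cells and even configurations $O$, including the empty one.

\begin{lemma}[Cutting error]\label{lem:cut}
We have
\[
 \limsup_{\lambda\to\infty}\frac{\Var R}{\lambda^{1-2/d}}
 \le r(A,s):=C\bigl\{A^{-(1-2/d)}+A^{-2/d}+\varepsilon(s/A)+s^{-(1-2/d)}\bigr\}.
\]
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lem:martingale} with $p=2$. The first input consists of all points in light cells. The others are the configurations in the remaining cells, whose means are at least $s/A\ge1$. Order these cells by applying \eqref{eq:order} to their centers. We may take $w_i=C$ for the first and last inputs, and otherwise $C$ times the distance between consecutive centers. Then
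\[
 \sum_iw_i^2\le Ck^{d-2}\le C(\lambda/s)^{1-2/d}.
\]

Let $\xi$ be one input, completed in its cell, or in $D$ if it is the light input. The total cost equals $H(\bar\xi+O)$. Here $O$ consists of the other sample points, the global completion label if present, and a second copy of the corner added to $\xi$ if $|\xi|$ is odd. This configuration is even, and is an exterior when $\xi$ belongs to a single cell. Given the other inputs it has two possible values, one for each parity of $\xi$. It follows that
\[
 \E(R-R^{(i)})^2\le
 \begin{cases}
 4\sup_O\Var F_O(\bar\xi)&\text{for a good cell},\\
 4\sup_O\Var H(\bar\xi+O)&\text{for the other inputs},
 \end{cases}
\]
where the first supremum is over exteriors of the cell and the second is over even configurations.

By Lemma~\ref{lem:moments}, this is at most $C(1+\lambda/A)^{1-2/d}$ for the light input and at most $Ch^2u_Q^{1-2/d}$ for a bad cell. For a good cell, Theorem~\ref{thm:boundary}(ii), scaling, and \eqref{eq:coupling} give the bound
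\[
 C\varepsilon(s/A)\,h^2u_Q^{1-2/d}+o(h^2).
\]
The error terms sum to $o(\lambda^{1-2/d})$. Finally, for any family of cells of total volume $V$, H\"older's inequality gives $\sum_Qh^2u_Q^{1-2/d}\le V^{2/d}\lambda^{1-2/d}$.
\end{proof}

\subsection{The Poisson limit}

Let $V_\lambda$ be the vector on the left of \eqref{eq:main-poisson}. Under the uniform law, write its covariance at mean count $u$ as
\[
 \Gamma(u)=\begin{pmatrix}\gamma_2(u)&\gamma_1(u)\\ \gamma_1(u)&1\end{pmatrix}.
\]
The entries are continuous in $u>0$, as their Poisson series show. They are bounded on $[1,\infty)$ by Lemma~\ref{lem:moments}.

For general $\mu$, obtain $\widetilde V_\lambda$ from $V_\lambda$ by replacing $P_{\lambda,\mu}$ with $P_{\lambda,\mu}-R$. Split the count outside the good cells into at most $\lambda+1$ independent Poisson variables of mean at most one. Then $\widetilde V_\lambda$ is a sum of $O(\lambda)$ independent centered vectors with third absolute moments $O(\lambda^{-3/2})$, for fixed $A$ and $s$.

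For $j=1,2$, we have $h^ju_Q^{1-j/d}=\lambda^{1-j/d}h^dg_k^{1-j/d}$ on $Q$. By \eqref{eq:coupling} and bounded convergence, the covariance of $\widetilde V_\lambda$ tends to the matrix $\Gamma_{A,s}$ obtained from $\Gamma$ by replacing $\gamma_j$ with
\[
 \int_{\{1/A<g<A\}}g^{1-j/d}\,\gamma_j(sg)\,dx .
\]
Lyapunov's theorem and Lemma~\ref{lem:cut} now give
\begin{equation}\label{eq:approx}
 \limsup_{\lambda\to\infty}W_2\bigl(V_\lambda,\mathcal N_2(0,\Gamma_{A,s})\bigr)^2\le r(A,s).
\end{equation}
Note that $r(A,s)\to0$ when first $s\to\infty$ and then $A\to\infty$.

For the uniform law, $\Gamma_{A,s}=\Gamma(s)$ for every $A$. By \eqref{eq:approx} and the triangle inequality, the laws $\mathcal N_2(0,\Gamma(s))$ are Cauchy in $W_2$ as $s\to\infty$. Hence $\Gamma(s)$ converges to a covariance matrix, and we may define
\begin{equation}\label{eq:constants}
 \kappa=\lim_{s\to\infty}\gamma_1(s),\qquad
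 \sigma^2=\lim_{s\to\infty}\gamma_2(s)-\kappa^2\ge0,\qquad
 \beta=\frac{\kappa}{1-1/d}.
\end{equation}
For general $\mu$, let $s\to\infty$ and then $A\to\infty$ in \eqref{eq:approx}. This proves \eqref{eq:main-poisson}.

Termwise differentiation of the Poisson series gives
\[
 \frac{d}{d\lambda}\E P_{\lambda,\mu}=\lambda^{-1}\Cov(P_{\lambda,\mu},N)=(\kappa I_1+o(1))\lambda^{-1/d}.
\]
Integration yields $\lambda^{-(1-1/d)}\E P_{\lambda,\mu}\to\beta I_1$.

\subsection{Fixed sample sizes}

We follow the count-window argument of \citet{Su2026}. For $n\ge4$, put
\[
 Z_j=\frac{H_{j,\mu}-\E P_{n,\mu}}{n^{1/2-1/d}},
\]
and let $\varphi$ be $1$-Lipschitz with $|\varphi|\le1$.

Partition $D$ into $\lceil n^{1/d}\rceil^d$ equal cubes, and let $Q_1,\dots,Q_m$ be those of positive mass. Given a sample of size $j\ge n/2$, choose $Q_i$ with probability $\mu(Q_i)$, add two independent points with law $\mu(\cdot\mid Q_i)$, and shuffle the labels. By \eqref{eq:triangle}, the cost changes by at most $Cn^{-1/d}$. The density of the new sample relative to $\mu^{\otimes(j+2)}$ is the average, over all pairs of its points, of
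\[
 \psi(x,y)=\sum_i\mu(Q_i)^{-1}\1\{x,y\in Q_i\}.
\]
Since $\int\psi(x,y)\,\mu(dy)=1$ for $\mu$-almost every $x$, distinct pairs give uncorrelated terms. The density thus has variance $(m-1)/\binom{j+2}2\le C/n$. It follows that $|\E\varphi(Z_{j+2})-\E\varphi(Z_j)|\le Cn^{-1/2}$.

Adding a single point changes the completed cost by at most $C$. Therefore, for $0<\delta\le1$ and $|j-n|\le\delta\sqrt n$,
\begin{equation}\label{eq:window}
 |\E\varphi(Z_j)-\E\varphi(Z_n)|\le C\delta+Cn^{-(1/2-1/d)}\,\1\{j-n\text{ is odd}\}.
\end{equation}

Let $N$ be an independent Poisson variable of mean $n$. By \eqref{eq:main-poisson}, the pair $(Z_N,(N-n)/\sqrt n)$ converges in law to $(G_0+\kappa I_1G_1,G_1)$. Here $G_0$ and $G_1$ are independent centered Gaussians, with variances $(\sigma^2+\kappa^2)I_2-\kappa^2I_1^2$ and $1$. Average \eqref{eq:window} over the law of $N$ given $|N-n|\le\delta\sqrt n$. This yields
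\[
 \limsup_{n\to\infty}|\E\varphi(Z_n)-\E\varphi(G_0)|\le C\delta .
\]
Since $\delta$ is arbitrary, $Z_n$ converges in law to $G_0$.

By Stirling's formula, the event that $|N-n|\le\delta\sqrt n$ and $N-n$ is even has probability at least $c\delta$. Average \eqref{eq:window} over this event, with $\varphi(x)=\min\{1,(|x|-t)_+\}$ and $t\ge1$. Lemma~\ref{lem:moments} with $p=8$ gives
\[
 \Pp(|Z_n|>t+1)\le C\delta^{-1}\Pp(|Z_N|>t)+C\delta\le C\delta^{-1}t^{-8}+C\delta .
\]
The choice $\delta=t^{-4}$ shows that the variables $Z_n^2$ are uniformly integrable. Hence $\E Z_n\to0$ and $\E Z_n^2\to\Var G_0$, which proves \eqref{eq:main-fixed}.

\section{Positivity of the limiting variance}\label{sec:positive}

The next proposition completes the proof of Theorem~\ref{thm:main}. One added point has a positive mean cost, while two coincident points cost nothing. This forces a second-order term in the variance that the total count does not explain.

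\begin{proposition}\label{prop:positive}
The constants in \eqref{eq:constants} satisfy $\beta>0$ and $\sigma^2\ge c\kappa^{d+2}>0$.
\end{proposition}

\begin{proof}
Let $\mathcal P$ have unit intensity on $Q=[0,K]^d$, and write $G(\xi)=H(\bar\xi)$. A perfect matching has length at least half the sum of the nearest-neighbor distances. Thus $\E G(\mathcal P)\ge cK^d$ for large $K$, and $\beta>0$.

Put
\begin{align*}
 f_1(x)&=\E[G(\mathcal P+x)-G(\mathcal P)],\\
 f_2(x,y)&=\E[G(\mathcal P+x+y)-G(\mathcal P+x)-G(\mathcal P+y)+G(\mathcal P)].
\end{align*}
The variance of a square-integrable Poisson functional equals $\sum_{j\ge1}\|f_j\|_{L^2(Q^j)}^2/j!$, where $f_j$ is its expected $j$th difference \citep{LastPenrose2011}. In particular,
\[
 \Var G(\mathcal P)\ge\int_Qf_1^2+\frac12\int_{Q^2}f_2^2 .
\]

By \eqref{eq:triangle}, $f_2(x,x)=-2f_1(x)$, and $f_2(x,\cdot)$ is $2$-Lipschitz. Hence $|f_2(x,y)|\ge|f_1(x)|$ whenever $\nu(x-y)\le|f_1(x)|/2$. Since $|f_1|\le CK$, these points $y$ occupy a volume at least $c|f_1(x)|^d$ in $Q$. Therefore
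\[
 \Var G(\mathcal P)\ge\int_Q\bigl(f_1^2+c|f_1|^{d+2}\bigr).
\]
By scaling and the Mecke formula, $\Var G(\mathcal P)=K^d\gamma_2(K^d)$ and $\int_Qf_1=\Cov(G(\mathcal P),|\mathcal P|)=K^d\gamma_1(K^d)$. Jensen's inequality gives $\gamma_2\ge\gamma_1^2+c|\gamma_1|^{d+2}$ at $K^d$. Let $K\to\infty$.
\end{proof}

\section{Scope of the method}\label{sec:scope}

The full higher-dimensional analogue of Su's theorem would also include the tour length and the Held--Karp value. We have not proved it. Our argument uses two features of matching. First, Lemma~\ref{lem:moats} gives an exact dual description of the cost, and we know of no counterpart for tours. Second, a tight moat is crossed once by each matching, which produces the cancellation in \eqref{eq:alternating}. The Held--Karp relaxation has a dual solution, but its tight cuts have capacity two, and different alternating paths can interact through one cut. Some input beyond a surface bound seems necessary for these problems. The three-dimensional random-field Ising model satisfies such a bound and still has ground states that depend on the boundary condition \citep{Imbrie1985}.

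For matching, the proof gives no rate of convergence. It also does not show that the optimal matching is locally determined, because it controls the effect of deep blocks without excluding them. If the depth of a typical point is tight as $K\to\infty$, then Proposition~\ref{prop:shallow} gives the stronger conclusion that the exterior has a vanishing average effect on the gradient of the cost. We leave this tightness open.

\end{document}
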